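# Noise-Induced Synchronization of the Lorenz System: A Proof and a Scaling Law for Small $b$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Lorenz systems driven by a common zero-mean Gaussian white noise of intensity $\epsilon$ in the $y$ equation. For any Prandtl number $p>1$, any Rayleigh number $r>1$ and small enough values of the third parameter $b$, we prove that increasing the noise changes the largest Lyapunov exponent from positive to negative. The transition takes place at $\epsilon$ of order $b^{3/4}$ and obeys a scaling law that is the same for all $p$ and $r$. Above it, and up to $\epsilon=b^{-\beta}$ for any $\beta<3/2$, all trajectories synchronize exponentially fast with probability one. At fixed $\epsilon$ the exponent is $-2b+O(b^{3/2})$. Finally, we show that the synchronization is structurally stable.

**Simulations have long indicated that two uncoupled Lorenz systems end up on the same trajectory when they receive the same unbiased random signal. The effect is hard to prove, because the noise enters only one equation, the stationary distribution is unknown, and the flow stretches some directions while it contracts others. Here we give a proof, without numerical input, when the variable $z$ relaxes slowly. In this limit the Lorenz system acts as a thermostat. Weak noise sustains oscillations that separate nearby trajectories, while stronger noise damps the separation. The analysis also gives a formula for the scale of noise at which one behavior gives way to the other.**

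## I. Introduction

That noise can make a chaotic system more orderly was noticed by Matsumoto and Tsuda [1]. Maritan and Banavar [2] later reported that a common noise makes different trajectories of the logistic map, or of the Lorenz system, coalesce. Pikovsky [3] objected that this requires a negative largest Lyapunov exponent, and others attributed the observation to a bias in the noise [4,5]. Lai and Zhou [6] then found maps that synchronize under unbiased noise.

The closest work to ours is that of Toral, Mirasso, Hernández-García and Piro [7]. They proved that Gaussian noise makes the exponent of a particular map negative. For the Lorenz system with white noise in the $y$ equation, they found numerically that the exponent falls from about $0.9$ without noise to about $-0.2$ at $\epsilon=40$. Zhou and Kurths [8] related this kind of synchronization to contracting regions of phase space. Reference [7] left open how to determine the parameters and noise levels that give a negative exponent.

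Rigorous results have since been obtained in other settings. Noise-induced order has been proved for certain maps and skew products [9,10]. Flandoli, Gess and Scheutzow [11] gave general conditions for synchronization, and remarked that their techniques do not cover the Lorenz system. For the Lorenz system with $r<1$ and noise in the $z$ equation, strong noise destabilizes the invariant $z$ axis [12,13]. Liu and Sun [14] proved weak synchronization in that model for small noise. There, however, the noiseless system already has a globally attracting fixed point. We know of no earlier proof that additive noise in the $y$ equation changes the exponent of a Lorenz system from positive to negative.

In this paper we prove such a transition for the equations of Ref. [7], together with synchronization of all initial conditions. The result holds for every $p>1$ and $r>1$, including $p=10$ and $r=28$, provided that $b$ is small. It does not cover the classical value $b=8/3$.

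Section II states the results. Section III relates the exponent to synchronization, and Sec. IV estimates the stationary distribution. Section V proves that the exponent is negative, and Sec. VI analyzes the threshold. Section VII treats parameter mismatch, and Sec. VIII gives the conclusions.

## II. The Lorenz system

We consider
$$
dx=p(y-x)\,dt,\qquad dy=(-xz+rx-y)\,dt+\epsilon\,dW,\qquad dz=(xy-bz)\,dt, \tag{1}
$$
where $W$ is a standard Brownian motion. Write $\mathbf x=(x,y,z)$, $\mathbf f$ for the drift, and $\varphi_t$ for the flow at a fixed realization of the noise.

For $U=1+x^2+y^2+(z-r-p)^2$, Itô's formula shows that the drift of $U^j$ is at most $C_j-c_jU^j$, with $c_j>0$. Hence all moments stay bounded in time. Stationary measures exist, and they have moments of every order.

Let $\mathbf e$ be the direction of a tangent vector carried by the linearized flow. For each stationary measure $\nu$ of $(\mathbf x,\mathbf e)$, set
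$$
\lambda(\nu)=\int \mathbf e\cdot D\mathbf f(\mathbf x)\,\mathbf e\;d\nu,\qquad \lambda_-=\inf_\nu\lambda(\nu),\qquad \lambda_+=\sup_\nu\lambda(\nu).
$$
For every initial point and direction, almost surely,
$$
\lambda_-\le\liminf_{t\to\infty}\frac1t\ln|D\varphi_t\,\mathbf e|\le\limsup_{t\to\infty}\frac1t\ln|D\varphi_t\,\mathbf e|\le\lambda_+ . \tag{2}
$$
This is the argument of Furstenberg and Kifer [15]. The martingales in Itô's formula, for $U^j$ and for a countable dense family of test functions, are almost surely $o(t)$. The occupation measures of $(\mathbf x,\mathbf e)$ therefore have bounded moments and stationary limit points, which gives (2). In particular, the largest Lyapunov exponent lies in $[\lambda_-,\lambda_+]$.

The natural units of noise and of growth rate turn out to be
$$
\epsilon_*=\sqrt2\left[\frac{b(r-1)(p+1)}{p}\right]^{3/4},\qquad \lambda_*=\left[\frac{bp(r-1)}{p+1}\right]^{1/2}. \tag{3}
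$$

**Theorem.** *There are a continuous function $F$ on $(0,\infty)$ and absolute constants $0<\hat\epsilon_1<\hat\epsilon_2$, with $F>0$ on $(0,\hat\epsilon_1]$ and $F<0$ on $[\hat\epsilon_2,\infty)$, such that the following holds for every fixed $p>1$ and $r>1$.*

*(i) Scaling law. As $b\to0$, $\lambda_\pm/\lambda_*-F(\epsilon/\epsilon_*)\to0$, uniformly for $\epsilon/\epsilon_*$ in compact subsets of $(0,\infty)$.*

*(ii) Chaos below the threshold. Let $0<\hat\epsilon_0<\hat\epsilon_1$. For $b$ small enough and $\hat\epsilon_0\le\epsilon/\epsilon_*\le\hat\epsilon_1$, we have $\lambda_->0$. Two trajectories with different initial conditions have probability zero of converging to each other.*

*(iii) Synchronization above the threshold. Let $\beta<3/2$. For $b$ small enough and $\hat\epsilon_2\epsilon_*\le\epsilon\le b^{-\beta}$, almost surely*
$$
\limsup_{t\to\infty}\frac1t\ln\operatorname{diam}\varphi_t(\mathcal B)\le\lambda_+\le-b\qquad\text{for every bounded }\mathcal B\subset\mathbb R^3 .
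$$

*(iv) Exact rate. For every fixed $\epsilon>0$, $\lambda_\pm=-2b+O(b^{3/2})$ as $b\to0$.*

The function $F$ is identified in Eq. (25), and the proof is completed at the end of Sec. VI.

## III. Lyapunov exponents and synchronization

A negative exponent is a local property. For Eq. (1) it has a global consequence.

**Proposition 1.** *Let $p,r,b,\epsilon>0$. If $\lambda_->0$, two distinct trajectories almost surely do not converge to each other. If $\lambda_+<0$, then almost surely $\limsup t^{-1}\ln\operatorname{diam}\varphi_t(\mathcal B)\le\lambda_+$ for every bounded $\mathcal B$.*

*Proof.* Since $\mathbf f$ is quadratic, the difference $\mathbf d\ne0$ of two solutions obeys $\dot{\mathbf d}=D\mathbf f(\mathbf x+\mathbf d/2)\,\mathbf d$. On the event $\mathbf d\to0$, the argument for (2) applies to $(\mathbf x,\mathbf d/|\mathbf d|)$ and gives $\liminf t^{-1}\ln|\mathbf d|\ge\lambda_-$. If $\lambda_->0$, this event must have probability zero.

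For the second claim we combine recurrence, controllability and local stability, as in Refs. [11,14]. Fix $\lambda'\in(\lambda_+,0)$.

*Recurrence.* Following Ref. [16], subtract from $y$ the stationary solution of $d\Omega=-\Gamma\Omega\,dt+\epsilon\,dW$. Along every trajectory, $\tilde U=U(x,y-\Omega,z)$ satisfies
$$
d\tilde U/dt\le-(c-C|\Omega|)\,\tilde U+C_\Gamma(1+\Omega^2), \tag{4}
$$
with $c,C>0$ independent of $\Gamma$. Choose $\Gamma$ so large that $C\,\mathbb E|\Omega|<c$. By Gronwall's inequality, $\tilde U$ is at most a finite stationary ergodic process plus a term that tends to zero uniformly on $\mathcal B$. So there is a fixed ball $K$ such that, almost surely, $\varphi_j(\mathcal B)\subset K$ for infinitely many integers $j$.

*Controllability.* Here we use the observation of Gade and Basu [5] that a biased forcing creates a stable fixed point. Replace the noise by the constant that makes $\mathbf x_*=(\sqrt{2rb},\sqrt{2rb},2r)$ an equilibrium. The deviation $\mathbf d=\mathbf x-\mathbf x_*$ then obeys, exactly,
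$$
\frac12\frac{d}{dt}\Big(\frac rp d_1^2+d_2^2+d_3^2\Big)=-rd_1^2-d_2^2-bd_3^2+\sqrt{2rb}\,d_1d_3 .
$$
The right side is negative definite. Solutions depend continuously on $W$ in the uniform norm on finite time intervals, and Wiener measure has full support. Hence, with positive probability, the noisy flow sends $K$ into any given neighborhood of $\mathbf x_*$.

*Local stability.* Take a limit point of the time-averaged laws of $\varphi_t(\mathbf x_*)$. It has an ergodic component $\pi$ carried by the closure of the union of the supports of these laws. By (2) and Kingman's theorem, $\mathbb E_\pi\ln\|D\varphi_T\|<\lambda'T$ for large $T$. Choose such a $T$ for which the time-$T$ shift is ergodic; only countably many values are excluded.

By monotone convergence, the inequality persists when $\|D\varphi_T\|$ is replaced by its supremum over a small enough ball around the initial point. Equation (4) gives the integrability needed here, also for the supremum over intermediate times. Birkhoff's theorem and the mean value inequality now show that a ball of positive random radius around a $\pi$-typical point shrinks at least as fast as a multiple of $e^{\lambda't}$. Consequently some fixed open ball with rational center and radius, and with positive $\pi$-measure, shrinks in this way with positive probability.

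By the choice of $\pi$, this ball can be reached from $\mathbf x_*$ with positive probability. By continuity, a whole small neighborhood of $\mathbf x_*$ can be sent into it. Thus $K$ shrinks at rate $\lambda'$ with some probability $p_K>0$.

By recurrence, the conditional probability that $\mathcal B$ shrinks at rate $\lambda'$, given the noise up to time $j$, is at least $p_K$ infinitely often. Lévy's zero-one law shows that this event has probability one. Finally, let $\lambda'\downarrow\lambda_+$ and exhaust $\mathbb R^3$ by balls. ∎

## IV. The stationary distribution

### A. Scaled variables

From now on $p>1$ and $r>1$ are fixed, and $b$ is small. Put
$$
\gamma=p+1,\qquad\delta=\frac b\gamma,\qquad\rho=\frac{p(r-1)}{\gamma^2},\qquad g=\frac{\gamma}{2p-b}.
$$
Then $g$ stays in a compact subset of $(\frac12,1)$. We measure the noise by the positive root $\kappa$ of
$$
\kappa(\kappa+\rho)=\frac{p^2(2p-b)\,\epsilon^2}{4b\gamma^5}, \tag{5}
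$$
and we set $\mu=\delta(\kappa+\rho)$. Define $X$ and $\sigma$ by
$$
x=\gamma\sqrt{2g\mu}\,X,\qquad p(z-r+1)-\tfrac12x^2=\gamma^2\kappa\sigma .
$$
In the time $t'=\gamma t$, and with $\xi$ a unit white noise, Eq. (1) becomes
$$
\ddot X+\dot X+(\kappa\sigma+g\mu X^2)X=\sqrt{2\kappa}\,\xi,\qquad \kappa\dot\sigma=\mu X^2-\delta(\kappa\sigma+\rho). \tag{6}
$$

These equations suggest the mechanism. If $\sigma$ is frozen and the cubic term is dropped, the mean of $X^2$ is $1/\sigma$. The averaged equation for $\sigma$ then has a stable point at $\sigma=1$, with relaxation rate $b(2+\rho/\kappa)$ in the original time. The task is to show that this rate also governs the separation of trajectories.

Introduce the parameters
$$
a=\frac{\kappa}{1+\kappa},\qquad\theta=\frac\kappa{\kappa+\rho},\qquad\eta^2=\frac{\mu}{a\kappa}=\delta\Big(1+\frac\rho\kappa\Big)\Big(1+\frac1\kappa\Big),\qquad\alpha=a\eta .
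$$
The parameter $\eta$ decreases as $\epsilon$ increases, and
$$
\eta^2\ge\delta,\qquad \alpha^2\le\delta\max(1,\rho),\qquad a\gamma\eta^2(1+\theta)=b(2+\rho/\kappa). \tag{7}
$$
Introduce also the variables
$$
V=\frac{\dot X}{\sqrt\kappa},\quad Y=\sqrt{1-a}\,X+\sqrt a\,V,\quad n=\frac{\sigma-1}\eta,\quad w=1+\theta\eta n,\quad Z=\alpha\eta X^2 .
$$
In the time $\tau=at'$, with $W$ again a standard Brownian motion, the exact equations are
$$
\begin{aligned}
dX&=\frac{\sqrt\kappa}{a}V\,d\tau,\qquad dn=\eta(X^2-w)\,d\tau,\\
dV&=-\frac1a\big[V+\sqrt\kappa\,(\sigma+gZ)X\big]d\tau+\sqrt{2/a}\;dW .
\end{aligned}\tag{8}
$$
They imply $dY=-\sqrt{1+\kappa}\,(\sigma+gZ)X\,d\tau+\sqrt2\,dW$.

Let $L$ be the generator in the time $\tau$, and let $\langle\cdot\rangle$ denote the average in any stationary measure. We will use the energies
$$
E_c=\tfrac12Y^2+\tfrac12caV^2+(1+c)\big(\tfrac12a\sigma X^2+\tfrac14g\alpha^2X^4\big).
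$$
Their noise term is $\sqrt2\,(Y+c\sqrt aV)\,dW$, and
$$
LE_c=1+c-\sigma X^2-cV^2-\big(g-\tfrac{1+c}2\big)ZX^2-\tfrac{1+c}{2}\,wZ. \tag{9}
$$

### B. Uniform moments

**Lemma 2.** *Let $\Pi=1+|X|+|Y|+|n|$. For every $j$ and $\eta_0$ there are $b_0>0$ and $C$ such that $\langle\Pi^j\rangle+\langle V^2\rangle\le C$ whenever $b\le b_0$ and $\eta\le\eta_0$.*

*Proof.* All test functions below grow polynomially, so $L$ applied to them has mean zero. Constants are independent of $b$ and $\epsilon$. By (7), $\alpha$ is as small as we wish.

*Step 1: first identities.* Since $dw=\theta\eta^2(X^2-w)\,d\tau$, we have $w\ge0$ in any stationary state. Testing with functions of $n$ gives the conditional mean
$$
\langle X^2\mid n\rangle=w. \tag{10}
$$
Put $c_2=g-\frac12$. Averaging (9) with $c=c_2$ gives $\langle\sigma w\rangle+c_2\langle V^2\rangle\le2$. Since $\sigma w=w+w(w-1)/\theta$, it follows that $\langle w\rangle\le2$ and $c_2\langle V^2\rangle\le2+1/\theta$. The ratio $a/\theta$ is bounded, so $D_0=1+X^2+aV^2$ has bounded mean.

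*Step 2: a lower barrier.* For a small constant $c_1>0$, take $c=-c_1a$ and
$$
\Phi=E_c+\frac{3(\sigma-c_1)}{4\eta^2}.
$$
From $aV^2\le2(X^2+Y^2)$ we get $\frac12Y^2+\frac12caV^2\ge-c_1aX^2$. Multiplying $\Phi$ by $4\eta^2$, we see that $\Phi<0$ implies
$$
-\sigma>\frac{(1+c)gZ^2-4c_1Z-3c_1}{2(1+c)Z+3}\ge\max\Big\{0,\ \frac{gZ}2-\frac{3g}{4(1-c_1)}\Big\}-5c_1 .
$$
In particular, $\sigma<1$ and $w\le1$ there. By (9),
$$
L\Phi=1+c-\tfrac34w+c_1aV^2+X^2\Big[\tfrac34-\sigma-\big(g-\tfrac{1+c}2\big)Z-\tfrac{1+c}2\alpha\eta w\Big].
$$
On $\{\Phi<0\}$ the bracket is at least
$$
\frac34-\frac{3g}{4(1-c_1)}-5c_1+\frac{1-g-c_1}{2}\,Z-\frac{\alpha\eta}2 .
$$
Because $g$ stays away from $1$, we can fix $c_1$ so that $L\Phi\ge c_1D_0$ on $\{\Phi<0\}$ for all small $b$.

Let $\Xi=\max(-\Phi,0)$ and $l\ge2$. Since $(Y+c\sqrt aV)^2\le2D_0$, testing with $\Xi^{l+1}$ gives $c_1\langle\Xi^lD_0\rangle\le2l\langle\Xi^{l-1}D_0\rangle$. By Hölder's inequality,
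$$
\langle\Xi^l\rangle\le(2l/c_1)^l\langle D_0\rangle\le C. \tag{11}
$$

*Step 3: an upper bound.* Define
$$
\sigma_1=\max(\sigma,c_1),\quad \ell=\frac{\sigma_1-\sigma}\eta,\quad H=1+E_{c_2}+\tfrac12\ell^2,\quad D=\sigma_1X^2+V^2+ZX^2 .
$$
The quadratic form $\frac12\ell^2-\frac{1+c_2}2\ell\,(\alpha X^2)+\frac{(1+c_2)g}4(\alpha X^2)^2$ is positive definite, because $1+c_2<2g$. Hence
$$
C^{-1}\big(1+Y^2+aV^2+a\sigma_1X^2+\alpha^2X^4+\ell^2\big)\le H\le C(1+D+\ell^2). \tag{12}
$$
Equation (9) gives $LH\le2+\eta\ell-\frac12c_2D$, and the quadratic variation of $H$ grows at a rate at most $CH$. Testing with $H^{l+1}$ yields $\langle H^lD\rangle\le C\langle H^l(1+\ell)\rangle$.

Where $C(1+\ell)\le D/2$, the right side is absorbed by the left. Elsewhere, (12) bounds $H$ by a multiple of $(1+\ell)^2$. Therefore
$$
\langle H^lD\rangle\le C\big(1+\langle\ell^{2l+1}\rangle\big). \tag{13}
$$

*Step 4: closing the estimate.* On $\{\ell>0,\ X^2\le2\}$ we have $E_{-c_1a}\le C+aV^2$. The inequality $\Phi\ge-\Xi$ then gives $\ell\le C(1+\Xi+\alpha V^2)$. When $\ell>0$ we have $w\le1$, so by (10) the event $X^2\le2$ has conditional probability at least $\frac12$ given $n$. Using (12) and (13),
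$$
\langle\ell^{2l+1}\rangle\le2\langle\ell^{2l+1}\mathbf 1_{X^2\le2}\rangle\le C\langle\ell^{2l}(1+\Xi)\rangle+C\alpha\big(1+\langle\ell^{2l+1}\rangle\big).
$$
For small $\alpha$, (11) and Hölder's inequality bound $\langle\ell^{2l+1}\rangle$. Then (12) and (13) bound $\langle V^2\rangle$ and $\langle H^l\rangle$, and hence the moments of $Y$.

If $\kappa\ge1$, then $X^2\le CH$. If $\kappa\le1$, the equation $\dot X=\sqrt{1+\kappa}\,Y-X$ shows that each $L^j$ norm of $X$ is at most $\sqrt2$ times that of $Y$.

*Step 5: moments of $n$.* Test with $n^{2l+1}E_0$, and use (10) and $\sigma w-1=\eta n(1+\theta\sigma)$. This gives
$$
\langle n^{2l+2}(1+\theta\sigma)\rangle=(2l+1)\langle n^{2l}(X^2-w)E_0\rangle-\alpha\big\langle n^{2l+1}\big(c_2X^4+\tfrac12wX^2\big)\big\rangle .
$$
We have $|E_0|\le CH$. The term containing $wX^2$ is nonpositive for $n>0$, and $w\le1$ for $n<0$. So the right side is at most $C\langle(1+|n|)^{2l+1}H(1+X^4)\rangle$.

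On the left, $1+\theta\sigma=\theta+w$ is nonnegative, and it is at least $1$ when $\sigma\ge0$. When $\sigma<0$ we have $|n|\le\ell/c_1$, which is already controlled. Hölder's inequality, with the previous steps applied at a higher order, now bounds $\langle n^{2l+2}\rangle$. ∎

In pointwise estimates below, $O(\varkappa)$ denotes a quantity bounded by $C\varkappa\,\Pi^C$, with $C$ uniform in the regime considered. By Lemma 2, its mean is at most a constant times $\varkappa$. Each argument uses only finitely many moments. For any fixed $c>0$ and $j\ge1$,
$$
O(\varkappa)\le c+O(\varkappa^j). \tag{14}
$$

## V. Negative Lyapunov exponents

Let $(u,v,m)$ be a tangent vector in the coordinates $(X,V,n)$, and let $h=\sqrt{1-a}\,u+\sqrt a\,v$ be the variation of $Y$. From now on $L$ includes the tangent dynamics, and $\langle\cdot\rangle$ refers to an arbitrary stationary measure $\nu$ of $(\mathbf x,\mathbf e)$.

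We will use several state-dependent norms $N$. At fixed parameters, the logarithm of the ratio of each to the Euclidean norm is a smooth function of $(\mathbf x,\mathbf e)$ with polynomially bounded derivatives. Its drift has mean zero, so
$$
\lambda(\nu)=a\gamma\,\langle L\ln N\rangle . \tag{15}
$$

### A. The synchronization window

**Proposition 3.** *Let $\beta<3/2$, and let $l\ge1$ be an integer with $l(3-2\beta)\ge3$. There are $\eta_1>0$ and $C$ such that, if $\eta\le\eta_1$ and $\epsilon\le b^{-\beta}$,*
$$
\lambda_+\le-(1-C\eta^{1/l})\,b\,(2+\rho/\kappa).
$$

*Proof.* By (7), small $\eta$ forces small $b$. Put $\iota=\eta^2\sqrt{1+\kappa}$. If $\kappa\le1$, then $\iota\le2\eta^2$. If $\kappa\ge1$, then $\eta^2\asymp b$, and (5) gives $\iota\le Cb^{(3-2\beta)/4}$. In both cases
$$
\iota^{2l}\le C\eta^3. \tag{16}
$$

Let $\bar\sigma\ge\frac14$ be a fixed smooth function of $\sigma$, equal to $\sigma$ for $\sigma\ge\frac12$ and constant for $\sigma\le0$. Since $\sigma<\frac12$ implies $\eta|n|>\frac12$, the difference $\bar\sigma-\sigma$ and its derivative are $O(\eta^j)$ for every $j$. With primes denoting $d/d\tau$, the linearized equations are
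$$
u'=\frac{\sqrt\kappa}av,\qquad v'=-\frac1a\big[v+\sqrt\kappa\,(\bar\sigma u+\Delta)\big],\qquad m'=\eta(2Xu-\theta\eta m), \tag{17}
$$
where $\Delta=(\sigma-\bar\sigma+3gZ)u+\eta Xm$. They imply $h'=-\sqrt{1+\kappa}\,(\bar\sigma u+\Delta)$.

*The oscillator.* The form $Q=h^2+av^2+2a\bar\sigma u^2$ satisfies $C^{-1}(u^2+av^2)\le Q\le C(\bar\sigma u^2+v^2)$, and
$$
Q'=-2\bar\sigma u^2-2v^2-2(u+2\sqrt\kappa\,v)\Delta+O(\eta^2)u^2 . \tag{18}
$$
The first two terms are at most $-c_3Q$ for a constant $c_3>0$. Also $|u+2\sqrt\kappa v|\le C\sqrt{(1+\kappa)Q}$. Put $P=A\eta^2Q$, with a constant $A$ chosen below.

*The slow variable.* We remove the fast fluctuations of $n$ with a corrector, a device used for the Lorenz system in Ref. [12]. Let $S=\int\bar\sigma\,dn+\eta E_0$. By (9),
$$
dS=\Big[\eta(\bar\sigma-\sigma)(X^2-w)-\eta^2n(1+\theta\sigma)-\eta^2\alpha\big(c_2X^4+\tfrac12wX^2\big)\Big]d\tau+\sqrt2\,\eta Y\,dW .
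$$
The variation of $S$ is
$$
M=(\bar\sigma+\tfrac12Z)\,m+\eta\big[Yh+a(\sigma+gZ)Xu\big].
$$
It follows that $m=(1+O(\eta))M+O(1)\sqrt P$ and $\Delta=O(\eta)(|M|+\sqrt P)$. Linearizing the equation for $S$, and using (18), we obtain
$$
\begin{aligned}
dM&=\big[-\eta^2(1+\theta)M+O(\eta^3)|M|+O(\eta^2)\sqrt P\,\big]d\tau+\sqrt2\,\eta h\,dW,\\
P'&\le-c_3P+O(\iota)\sqrt P\,\big(|M|+\sqrt P\big).
\end{aligned}\tag{19}
$$

*The norm.* Take $N^{2l}=M^{2l}+P^l$. Only $M$ has a noise term, and $\eta^2h^2\le P/A$. The Itô correction to $\ln N^{2l}$ is therefore
$$
\eta^2h^2\,\frac{2lM^{2l-2}\big[(2l-1)P^l-M^{2l}\big]}{N^{4l}}\le\frac{4l^2}{A}\frac{P^l}{N^{2l}} .
$$
Choose $A=16l/c_3$. Then (19) gives
$$
\begin{aligned}
N^{2l}L\ln N^{2l}\le{}&-2l\eta^2(1+\theta)M^{2l}-\tfrac34lc_3P^l+O(\eta^3)N^{2l}\\
&+O(\eta^2)N^{2l-1}P^{1/2}+O(\iota)NP^{l-1/2}.
\end{aligned}
$$
By Young's inequality, the last line is at most $\frac12lc_3P^l+O(\eta^{4l/(2l-1)}+\iota^{2l})N^{2l}$. If $\eta^2\le c_3/16$, we conclude from (16) that
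$$
L\ln N\le-\eta^2(1+\theta)+O(\eta^{2+1/l}).
$$
The claim follows from (15) and (7). ∎

### B. The exact rate

**Proposition 4.** *For fixed $\epsilon>0$, $|\lambda_\pm+2b|\le Cb^{3/2}$ for small $b$.*

*Proof.* We must show that tangent vectors spend little time in the rapidly contracting directions. Put $\zeta=b^{1/4}$, so that $\kappa\asymp\zeta^{-2}$ and $\eta\asymp\zeta^2$. Keep $M$, $Q$ and $P$ as above, now with $A=5$ and $N^2=M^2+P$. Define
$$
\tilde Q=Q+\frac{uh}{5\sqrt{1+\kappa}},\qquad R=\frac{\tilde Q}{N^2},\qquad s=\frac P{N^2},\qquad\omega=\frac{v^2}{u^2+v^2}.
$$
We take $\omega=0$ if $u=v=0$. Then $|\tilde Q-Q|\le C\zeta Q$, $h=v+O(\zeta)\sqrt Q$, and $Q=2(u^2+v^2)+O(\zeta)Q$.

Equations (17) and (18) give
$$
Q'=-Q,\qquad \tilde Q'=\big[-1+\tfrac15(\omega-\tfrac12)\big]Q,
$$
both up to errors $O(\zeta)(Q+N\sqrt Q)$. Together with (19), this gives $LN^2=[-s+\frac15s\omega+O(\zeta)]N^2$. The quadratic variation of $N^2$ grows at the rate $[\frac45s(1-s)\omega+O(\zeta)]N^4$. By Itô's formula,
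$$
LR=-\Big[\tfrac1{10}+(1-s)\big(1-\tfrac15\omega-\tfrac45s\omega\big)\Big]R+O(\zeta)\big(R+\sqrt R\big).
$$
The bracket is at least $\frac1{10}$, and $R\le C\zeta^{-4}$. Using (14) with $j=6$, we find $LR\le-R/20+O(\zeta^2)$. Hence $\langle R\rangle\le C\zeta^2$ and $\langle s\rangle\le C\eta^3$.

We also have $|P'|/N^2\le(1+O(\zeta))s+O(\eta\zeta)\sqrt s$, and the Itô correction to $\ln N$ is at most $Cs$ in absolute value. With (19), (14) and Young's inequality, these bounds give
$$
|L\ln N+\eta^2(1+\theta)|\le Cs+O(\eta^3).
$$
By (15) and (7), $|\lambda(\nu)+b(2+\rho/\kappa)|\le Cb^{3/2}$ for every $\nu$. Finally, $b/\kappa\le Cb^{3/2}$. ∎

## VI. The synchronization threshold

Let $b\to0$ with $\epsilon/\epsilon_*\to\hat\epsilon\in(0,\infty)$. From (3) and (5),
$$
\kappa\asymp b^{1/2},\qquad\eta\to\hat\epsilon^{-2},\qquad\gamma\kappa/\lambda_*\to\hat\epsilon^{2}. \tag{20}
$$
The oscillator is now overdamped. The formal limit of (8) is
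$$
dX=-(1+\eta n)X\,d\tau+\sqrt2\,dW,\qquad dn=\eta(X^2-1)\,d\tau . \tag{21}
$$
This is the adaptive Langevin thermostat [17], or Nosé–Hoover equation with Brownian heating [18], for a free particle. Its generator is $\partial_X^2-X\partial_X+\eta B$, where
$$
B=-nX\partial_X+(X^2-1)\partial_n
$$
is the Toda oscillator of laser physics [19]. The process does not explode, because the drift of $X^2+n^2$ is $2-2X^2-2\eta n$. Both parts of the generator preserve the standard Gaussian measure $\pi_0$ on the plane.

The Jacobian of (21) is
$$
J=\begin{pmatrix}-1-\eta n&-\eta X\\2\eta X&0\end{pmatrix}.
$$
A tangent direction $e=(\cos\psi,\sin\psi)$ turns with angular velocity
$$
\Theta=(1+\eta n)\sin\psi\cos\psi+\eta X(1+\cos^2\psi).
$$

We use three standard facts about nonexplosive diffusions with smooth coefficients.

- A probability measure that annihilates the generator on $C_c^\infty$ is stationary (Echeverría's theorem [20]).
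- If the noise field and its iterated brackets with itself and the drift span the tangent space everywhere, stationary measures have smooth densities and the process is strong Feller [21].
- For a strong Feller process, distinct ergodic measures have disjoint supports.

For $(X,n,\psi)$, bracketing the drift once and twice with $\partial_X$ gives, modulo $\partial_X$, the fields $2\eta X\partial_n+\eta(1+\cos^2\psi)\partial_\psi$ and $2\eta\partial_n$. So the bracket condition holds.

Moreover, the point $(1,-1/\eta,0)$ can be approached from any initial state. The noise controls $X$ freely. Holding $X$ at $0$ or at $2$ brings $n$ to $-1/\eta$, and holding it at $1$ then rotates $\psi$ with $n$ fixed. This point thus lies in the support of every stationary measure.

It follows that $(X,n,\psi)$ has a unique stationary measure $\nu_\eta$. Since $\pi_0$ has a stationary lift by compactness of the circle, the marginal of $\nu_\eta$ is $\pi_0$. The exponent of (21) is
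$$
\Lambda(\eta)=\int e\cdot Je\;d\nu_\eta .
$$
It is continuous in $\eta$, by tightness and uniqueness.

### A. Convergence of the exponent

Convergence of the equations does not by itself imply convergence of their exponents. We must exclude the possibility that the tangent vector stays near the strongly contracting direction that disappears in the limit. A related difficulty is treated in Ref. [22].

**Proposition 5.** *In the limit (20), $\lambda_\pm/(\gamma\kappa)\to\Lambda(\hat\epsilon^{-2})$.*

*Proof.* We work in the time $t'$, whose generator is $L_0=aL$. Put $\bar Y=\sqrt{1+\kappa}\,Y$ and $q=\sqrt\kappa\,v$. Then
$$
\dot X=\bar Y-X,\qquad d\bar Y=O(\kappa)\,dt'+\sqrt{2\kappa}\,dW,\qquad\dot\sigma=O(\kappa),\qquad Z=O(\kappa).
$$
The tangent equations are
$$
\dot u=q,\qquad\dot q=-q-\kappa\big[(\sigma+3gZ)u+\eta Xm\big],\qquad\dot m=2\alpha Xu+O(\kappa^2)m .
$$
Define the vector $k=(k_1,k_2)$ by
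$$
k_1=u+q+\kappa\sigma q,\qquad k_2=m-\alpha(X+\bar Y)q .
$$
The terms of order $\kappa q$ cancel in its drift. With $\varsigma=\alpha\sqrt{2\kappa}\asymp\kappa^{3/2}$, we find
$$
\begin{aligned}
dk&=\big[\kappa Jk+O(\kappa^2)(|k|+|q|)\big]dt'-(0,\varsigma q)\,dW,\\
\dot q&=-q+O(\kappa)(|k|+|q|).
\end{aligned}\tag{22}
$$

The noise in (22) is much larger than the error of order $\kappa^2$, and it drives the tangent vector away from $k=0$. To use this, set
$$
N^2=|k|^2+4\varsigma^2q^2,\qquad R=\frac{q^2}{N^2},\qquad s=4\varsigma^2R\in[0,1].
$$
Since $\kappa^2|k||q|\le C\kappa^{1/2}N^2$, Eq. (22) gives $L_0N^2=[-\frac74s+O(\kappa^{1/2})]N^2$. The quadratic variation of $N^2$ grows at a rate at most $s(1-s)N^4$. Therefore
$$
L_0R\le\big[-2+\tfrac74s+s(1-s)\big]R+O(\kappa^{1/2})R+O(\kappa)\sqrt R .
$$
The bracket is at most $-\frac14$, and $R\le C\kappa^{-3}$. By (14) with $j=10$, $L_0R\le-R/8+O(\kappa^2)$. Thus every stationary measure satisfies
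$$
\langle R\rangle\le C\kappa^2 . \tag{23}
$$

Now put $e=k/N$. Using (22) and $\varsigma^2R\le\varsigma\sqrt R$, we get
$$
\begin{aligned}
L_0\ln N&=\kappa\,e\cdot Je+O(\kappa^{3/2})(1+\sqrt R),\\
de&=\big[\kappa\big(Je-(e\cdot Je)e\big)+O(\kappa^{3/2})(1+\sqrt R)\big]dt'+O(\kappa^{3/2})\sqrt R\,dW .
\end{aligned}\tag{24}
$$
By Lemma 2, the stationary laws of $(Y,n,e)$ are tight with bounded moments, and $\langle(X-Y)^2\rangle\le C\kappa$. By (23), $1-|e|^2=s$ tends to zero in mean.

Apply stationarity to a smooth compactly supported function of $(Y,n,e)$, and divide by $\kappa$. By (23), the errors in (24) vanish in the limit. Every limit law therefore annihilates the generator of $(X,n,\psi)$, so it equals $\nu_\eta$ with $\eta=\hat\epsilon^{-2}$. The first line of (24), together with (15), gives the claim for any choice of stationary measures. ∎

### B. A positive exponent at weak noise

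The period of the Toda oscillator depends on its amplitude. Such shear is known to produce positive exponents under weak noise [22–24]. We use the Fisher information identity and compactness strategy of Bedrossian, Blumenthal and Punshon-Smith [25]; see also Ref. [26]. We give the full argument for our case.

**Proposition 6.** *$\Lambda(\eta)\to\infty$ as $\eta\to\infty$.*

*Proof.* Let $f$ be the smooth density of $\nu_\eta$ with respect to $d\pi_0\,d\psi$. It satisfies
$$
(\partial_X^2-X\partial_X)f-\eta Bf-\partial_\psi(\Theta f)=0 .
$$
Define $\Psi_j$ by $\Psi_j(0)=\Psi_j'(0)=0$ and $\Psi_j''(f)=[(f+1/j)(1+f/j)]^{-1}$. Multiply the equation by $\Psi_j'(f)$ and by a cutoff in $(X,n)$, and integrate by parts. The cutoff can be removed because $0\le\Psi_j(f)\le C_jf$ and the marginal is Gaussian. We obtain
$$
\int\Psi_j''(f)\,(\partial_Xf)^2\,d\pi_0\,d\psi=-\int\partial_\psi\Theta\,\big[f\Psi_j'(f)-\Psi_j(f)\big]\,d\pi_0\,d\psi .
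$$
As $j\to\infty$, $\Psi_j''(f)$ increases to $1/f$ and the bracket increases to $f$. Also $-\partial_\psi\Theta=2e\cdot Je-\operatorname{tr}J$, and the mean of $\operatorname{tr}J$ is $-1$. Hence
$$
\int_{f>0}\frac{(\partial_Xf)^2}{f}\,d\pi_0\,d\psi=2\Lambda(\eta)+1 .
$$
Gaussian integration by parts and the Cauchy–Schwarz inequality now give, for every $\Upsilon\in C_c^\infty$,
$$
\Big|\int(\partial_X\Upsilon-X\Upsilon)\,d\nu_\eta\Big|^2\le\big(2\Lambda(\eta)+1\big)\int\Upsilon^2\,d\nu_\eta .
$$

Suppose that $\Lambda$ stays bounded along a sequence $\eta\to\infty$. A subsequence of $\nu_\eta$ converges to a measure $\nu_\infty$ with marginal $\pi_0$, and $\nu_\infty$ satisfies the last inequality with a finite constant. Dividing the stationary equation by $\eta$ shows that $\nu_\infty$ is invariant under the flow of $B$ acting on points and directions.

For $X\ne0$, the orbits of $B$ are the closed level curves of $\frac12(X^2+n^2)-\ln|X|$. Their period is analytic in the level. It is also unbounded, because the range of $n$ grows with the level and $n$ decreases at speed at most $1$. So the derivative of the period is nonzero on $\pi_0$-almost every orbit.

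On such an orbit, the linearized flow over one period is a nontrivial shear. Its only recurrent directions are tangent to the orbit. By Poincaré recurrence, $\nu_\infty$ is carried by the zero set of
$$
G=(X^2-1)\cos\psi+nX\sin\psi .
$$

Take $\Upsilon=\chi\,G\,\partial_XG$, with a cutoff $\chi\ge0$. This function vanishes $\nu_\infty$-almost everywhere, so the inequality forces $\int\chi(\partial_XG)^2\,d\nu_\infty=0$. Thus $G=\partial_XG=0$ almost everywhere. These are two linear equations for $(\cos\psi,\sin\psi)$, with determinant $-n(1+X^2)$. They require $n=0$, which contradicts the Gaussian marginal. ∎

### C. Proof of the Theorem

Define
$$
F(\hat\epsilon)=\hat\epsilon^{2}\Lambda(\hat\epsilon^{-2}). \tag{25}
$$
Part (i) follows from (20), Proposition 5 and the continuity of $\Lambda$.

Proposition 6 shows that $F>0$ near zero. Passing to the limit (20) in Proposition 3 gives $\Lambda(\eta)\le-\eta^2/2$ for small $\eta$, so $F<0$ near infinity. Since (21) contains neither $p$ nor $r$, the constants $\hat\epsilon_1$ and $\hat\epsilon_2$ are absolute. Part (ii) now follows from (i) and Proposition 1.

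For (iii), recall that $\eta$ decreases with $\epsilon$. By (20) and Proposition 3, there is $\hat\epsilon_3>\hat\epsilon_2$ such that $\lambda_+\le-b$ for $\hat\epsilon_3\epsilon_*\le\epsilon\le b^{-\beta}$ and small $b$. On the remaining interval $\hat\epsilon_2\le\epsilon/\epsilon_*\le\hat\epsilon_3$, part (i) gives the same bound, because $\lambda_*/b\to\infty$. Proposition 1 turns this bound into synchronization.

Part (iv) is Proposition 4. ∎

## VII. Structural stability

Reference [7] also examined two slightly different Lorenz systems driven by the same noise. It found occasional bursts of desynchronization, which occupy little time when the mismatch is small. The latter property holds throughout the window of part (iii).

**Corollary 7.** *Suppose that $\lambda_+<0$ at $(p,r,b,\epsilon)$. Let $\tilde{\mathbf x}$ solve (1) with the same noise and with parameters $(\tilde p,\tilde r,\tilde b)$. For any initial conditions, almost surely,*
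$$
\limsup_{T\to\infty}\frac1T\int_0^T|\mathbf x-\tilde{\mathbf x}|^2\,dt\le\mathcal E(\tilde p,\tilde r,\tilde b),
$$
*where $\mathcal E$ is nonrandom and tends to zero as $(\tilde p,\tilde r,\tilde b)\to(p,r,b)$.*

*Proof.* Let $\mathcal E$ be the supremum of the mean of $|\mathbf x-\tilde{\mathbf x}|^2$ over the stationary measures of the pair. The inequality follows as in (2). These measures have uniformly bounded moments near zero mismatch, and their limit points are stationary for two identical systems. By Proposition 1, such limits are carried by the diagonal. Hence $\mathcal E\to0$. ∎

By Chebyshev's inequality, the fraction of time during which the two systems differ by more than any fixed tolerance tends to zero with the mismatch.

## VIII. Conclusions and open questions

We have proved that, for small $b$, unbiased white noise in the $y$ equation takes the Lorenz system from a positive Lyapunov exponent to complete synchronization. In this regime the result answers the question of Ref. [7] about the noise required, up to a constant factor: it is of order $\epsilon_*$. Since $\epsilon_*\to0$ with $b$, any fixed noise intensity, however weak, synchronizes the system once $b$ is small enough.

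Here "chaos" means a positive exponent at a fixed realization of the noise. We have made no claim about the attractor at $\epsilon=0$, although the noiseless system cannot synchronize globally, since it has three equilibria.

The main open problem is the classical case $p=10$, $r=28$, $b=8/3$. Our estimates give no explicit bound on $b$ and do not establish synchronization there. At these values Eq. (3) gives $\epsilon_*\approx37.5$, close to the intensity $40$ at which Ref. [7] found a slightly negative exponent. This comparison is only suggestive, because we have not located the zeros of $F$. It also remains to decide whether $F$ has a single zero, and whether the exponent $3/2$ in part (iii) is optimal.
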